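\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Benjamin-Ono Equation for All Time:\\ A Universal Strichartz Bound for Soliton Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real $L^2$ solution $u$ of the Benjamin-Ono equation on the line satisfies $\|u-u^\sol\|_{L^6(\R\times\R)}\le C\|u_0\|_{L^2}$. Here $u^\sol$ is the multisoliton solution, possibly of infinite order, with the same discrete scattering data as $u$, and $C$ is an absolute constant. No smallness, decay or genericity is assumed. The proof combines a new bilinear estimate for the Lax flow with a pointwise comparison of potentials that share their discrete data.
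\end{abstract}

\section{Introduction}
The dispersion of solutions of the linear equation $\partial_tw=\partial_x|D|w$ is measured, for all square-integrable data at once, by the Strichartz inequality
\begin{equation}\label{eq:lin}
\|w\|_{L^6(\R\times\R)}\le C\|w(0)\|_{L^2(\R)}.
\end{equation}
Global bounds of this type are known for large $L^2$ data in some nonlinear problems without solitons, such as the defocusing quintic Schr\"odinger equation \cite{Dodson} and the defocusing Davey-Stewartson II equation \cite{NRT}. When there are solitons, they must be subtracted first. One might then expect the constant to deteriorate if the solitons are numerous, slow, or of nearly equal speeds, since they take a long time to separate from each other and from the radiation.

We show that there is no such deterioration for the Benjamin-Ono (BO) equation
\begin{equation}\label{eq:BO}
\partial_tu+\partial_x(u^2)=\partial_x|D|u,\qquad u(0)=u_0\in L^2(\R,\R).
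\end{equation}
This problem is globally well-posed and conserves the $L^2$ norm \cite{IK,KLV}. Its solitons are
\[
R_p\Big(x-\frac{t}{\Im p}\Big),\qquad R_p(x):=\frac{2\Im p}{|x+p|^2},\qquad \Im p>0.
\]

Starting from the explicit formula of G\'erard \cite{Gerard}, Gassot, G\'erard, and Miller \cite{GGM1} proved soliton resolution for regular decaying data. In \cite{GGM2} they found that for generic rational data the solution has size $t^{-1/2}/\ln t$ and a universal profile in the region $x=O(t^{1/2})$. Soliton resolution was extended to infinite-order multisolitons by Gassot and G\'erard \cite{GG}, and to rough weighted data by Pan and Tian \cite{PT}. Badreddine, Killip, and Vi\c{s}an \cite{BKV} described every $L^2$ solution in moving windows. Most recently, Frank and Read \cite{FR} constructed the inverse scattering transform on all of $L^2$. They proved that every $L^2$ solution is, up to an error tending to zero in $L^2$, the sum of a multisoliton and a phase-modified linear wave.

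These theorems describe the limit $t\to\pm\infty$ for a fixed datum. They do not bound the time that the resolution takes, nor the size of the error at intermediate times, and an error that is $o(1)$ in $L^2$ need not have any integrability in time. On the quantitative side, Ifrim and Tataru \cite{IT} proved Strichartz bounds on bounded time intervals for small $L^2$ data, and almost global decay for small localized data. To our knowledge, no analogue of \eqref{eq:lin} on the whole time axis was known for $L^2$ solutions of \eqref{eq:BO}, even in the absence of solitons.

\subsection{Results}
Write $\widehat f(\xi)=\int\ee^{-\ii x\xi}f\,\dd x$, $\langle f,g\rangle=\int f\overline g$, and $\|\cdot\|$ for the $L^2$ norm. Let $\Pi$ be the orthogonal projection onto the Hardy space $L^2_+$. For real $u\in L^2$, the Lax operator
\[
L_uf:=Df-\Pi(uf),\qquad D:=-\ii\partial_x,
\]
is self-adjoint on $L^2_+$ with domain $H^1_+:=H^1\cap L^2_+$ and essential spectrum $[0,\infty)$. Its negative eigenvalues $\lambda_1<\lambda_2<\cdots$ are simple. Let $\sigma_j$ be the orthogonal projection of $\Pi u$ onto the $j$th eigenspace. We use the following known facts.

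\begin{enumerate}
\item[(F1)] One has $\|\sigma_j\|^2=2\pi|\lambda_j|$, and there are finitely many eigenvalues if $u$ is a Schwartz function \cite{Wu,BKV}. There are numbers $p_j$ with $\Im p_j=-1/(2\lambda_j)$ such that, as $\zeta\to\lambda_j$,
\begin{equation}\label{eq:Laurent}
1+(L_u-\zeta)^{-1}\Pi u=\frac{\sigma_j}{\lambda_j-\zeta}-\ii(x+p_j)\sigma_j+O_{H^1}(|\zeta-\lambda_j|)
\end{equation}
(see \cite[(2.4)]{FR}). The pairs $(\lambda_j,p_j)$ are the \emph{discrete data} of $u$.

\item[(F2)] The discrete data and the reflection coefficient $\beta\in L^2(0,\infty)$ satisfy
\[
\|u\|^2=4\pi\sum_j|\lambda_j|+\pi^{-1}\|\beta\|^2 .
\]
The map $u\mapsto(\beta,(\lambda_j,p_j)_j)$ is a homeomorphism from $L^2(\R,\R)$ onto the set of all such data with $\sum|\lambda_j|<\infty$. Convergence of data means convergence of $\beta$ in $L^2$, of $(\lambda_j)$ in $\ell^1$, and of each $p_j$ belonging to a limiting eigenvalue. The flow of \eqref{eq:BO} preserves $|\beta|$ and $\lambda_j$, and replaces $p_j$ by $p_j+2t\lambda_j$ \cite[Theorems A and 10.1]{FR}.

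\item[(F3)] The potentials with $\beta=0$ and $N<\infty$ eigenvalues are the sums of $N$ profiles $R_p$. For these, $\Pi u=\sum_j\sigma_j$ \cite{Sun,FR}.
\end{enumerate}

Given a solution $u$, let $u^\sol(t)$ be the potential with $\beta=0$ and the same discrete data as $u(t)$. By (F2), $u^\sol$ is an exact solution of \eqref{eq:BO}, $\|u^\sol(t)\|\le\|u_0\|$, and $u^\sol(0)$ depends continuously on $u_0$ in $L^2$. It is an $L^2$ limit of finite multisolitons, hence nonnegative. It vanishes when $L_{u_0}\ge0$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every real $u_0\in L^2(\R)$, the solution of \eqref{eq:BO} satisfies
\begin{equation}\label{eq:main}
\|u-u^\sol\|_{L^6(\R\times\R)}\le C\|u_0\|_{L^2(\R)}.
\end{equation}
\end{theorem}

In particular, soliton resolution holds uniformly on bounded subsets of $L^2$, in the sense that for every $\epsilon>0$,
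\[
\big|\{t\in\R:\ \|u(t)-u^\sol(t)\|_{L^6(\R)}>\epsilon\}\big|\le C^6\epsilon^{-6}\|u_0\|^6 .
\]
Here are some further consequences.

\begin{corollary}\label{cor:main}
Let $u_0\in L^2(\R,\R)$. The following statements hold with an absolute constant $C$.
\begin{enumerate}
\item[(i)] $\|u-u^\sol\|_{L^q_tL^r_x}\le C\|u_0\|$ whenever $2/q+1/r=1/2$ and $2\le r\le6$.
\item[(ii)] $\|\min(u,0)\|_{L^6(\R^2)}\le C\|u_0\|$.
\item[(iii)] $u\in L^6(\R^2)$ if and only if $L_{u_0}\ge0$, and then $\|u\|_{L^6(\R^2)}\le C\|u_0\|$. This applies to every $u_0\le0$.
\item[(iv)] If $L_{u_0}$ has $N<\infty$ negative eigenvalues, then $u-\sum_{j=1}^NR_{p_j}(x+2\lambda_jt)\in L^6(\R^2)$.
\end{enumerate}
\end{corollary}

All integration in time in the proof comes from one bilinear estimate. Let $X^*$ act by $\widehat{X^*f}=\ii\widehat f\,'$ on those $f\in L^2_+$ with $\widehat f\in H^1(0,\infty)$, and put $I_+(f):=\widehat f(0^+)$. Thus $X^*f=xf+I_+(f)/(2\pi\ii)$. For $u_0\in H^2$, it is shown in \cite{Gerard} (see also \cite[Lemma 4.1]{GGM1}) that
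\begin{equation}\label{eq:Omega}
\Omega_tf(z):=\frac1{2\pi\ii}I_+\big((X^*-2tL_{u_0}-z)^{-1}f\big),\qquad \Im z>0,
\end{equation}
defines a unitary operator on $L^2_+$ satisfying
\begin{equation}\label{eq:Lax}
\Omega_t\Pi u_0=\Pi u(t),\qquad L_{u(t)}\Omega_t=\Omega_tL_{u_0}.
\end{equation}
For $f,g\in L^2_+$, define
\[
\cB_x(f,g):=\int_\R\frac{|f(x)g(y)-f(y)g(x)|^2}{(x-y)^2}\,\dd y .
\]

\begin{theorem}\label{thm:bil}
For every real $u_0\in H^2(\R)$ and all $f,g\in L^2_+$,
\[
\int_\R\int_\R\cB_x(\Omega_tf,\Omega_tg)\,\dd x\,\dd t\le\pi\big(\|f\|^2\|g\|^2-|\langle f,g\rangle|^2\big).
\]
\end{theorem}

\subsection{Further remarks}
The bound in Theorem~\ref{thm:bil} does not involve $u_0$, and it holds when bound states are present. It counts crossings of two waves carried by the Lax flow, and a wave does not cross itself. For $u_0=0$ it is a variant of the bilinear identity of Ozawa and Tsutsumi \cite{OT}. The idea of working with two copies of the flow comes from interaction Morawetz estimates \cite{CGT,PV}, and the use of a positive commutator comes from Kato's theory of smooth operators \cite{Kato}.

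The rest of the proof takes place at a fixed point $(t,x)$. We study the function $\zeta\mapsto1+((L_{u(t)}-\zeta)^{-1}\Pi u(t))(x)$ of the spectral parameter. If the solution is large at $x$ while few crossings occur there, this function is close to a rational function with one real pole. Positivity of a spectral measure forces the pole to be negative, and \eqref{eq:Laurent} then forces $u$ and $u^\sol$ to nearly agree at $x$. Pointwise bounds on a scattering transform were used to obtain Strichartz estimates in \cite{NRT}, by a different mechanism.

Both sides of \eqref{eq:main} scale alike under $u\mapsto\ell u(\ell^2t,\ell x)$, and $6$ is the only space-time exponent with this property. The theorem complements \cite{FR} rather than containing it, since it does not identify the radiation profile. We do not know whether Corollary~\ref{cor:main}(i) extends to $r>6$.

\subsection{Outline of the paper}
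Theorem~\ref{thm:bil} is proved in Section~\ref{sec:bil}. In Section~\ref{sec:main} we state the pointwise comparison, deduce Theorem~\ref{thm:main} from it, and then prove it. Corollary~\ref{cor:main} is proved in the Appendix. Throughout, $\lesssim$ and $O(\cdot)$ involve absolute constants unless otherwise stated.

\section{Proof of Theorem~\ref{thm:bil}}\label{sec:bil}
\subsection{A two-particle equation at complex times}
Let $\mathcal H=L^2_+\otimes L^2_+$, the space of $\Phi(x,y)\in L^2(\R^2)$ with Fourier support in $Q=[0,\infty)^2$. Write $L=L_{u_0}$ and set
\[
Y\Phi:=(x-y)\Phi,\qquad P\Phi:=(D_x-D_y)\Phi-(\Pi\otimes\Pi)\big[(u_0(x)-u_0(y))\Phi\big].
\]
Thus $P=L\otimes1-1\otimes L$. Let $\mathcal S$ be the space of symmetric $\Phi\in\mathcal H$ for which $Y\Phi$ and $(D_x-D_y)\Phi$ belong to $L^2$, with the graph norm. Let $\mathcal A$ be the antisymmetric subspace of $\mathcal H$. Both $Y$ and $P$ are bounded from $\mathcal S$ to $\mathcal A$.

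For $\Phi\in\mathcal S$ we have $Y\Phi\in\mathcal H$. Hence the potential contributes the real number $-\iint(x-y)(u_0(x)-u_0(y))|\Phi|^2$ to $\langle Y\Phi,P\Phi\rangle$, and
\begin{equation}\label{eq:comm}
\Im\langle Y\Phi,P\Phi\rangle=\frac12\iint(x-y)(\partial_x-\partial_y)|\Phi|^2=-\|\Phi\|^2 .
\end{equation}
For $\tau=t+\ii s$ with $s>0$, it follows that
\begin{equation}\label{eq:coercive}
\|(Y-2\tau P)\Phi\|^2=\|(Y-2tP)\Phi\|^2+4s^2\|P\Phi\|^2+4s\|\Phi\|^2 .
\end{equation}

\begin{lemma}
For $\Im\tau>0$, the operator $Y-2\tau P:\mathcal S\to\mathcal A$ is an isomorphism.
\end{lemma}
\begin{proof}
Replace $u_0$ by $\theta u_0$ with $0\le\theta\le1$. By \eqref{eq:coercive}, the resulting operators are bounded below uniformly in $\theta$. By the method of continuity, it suffices to show that the range is dense when $\theta=0$.

Let $\Psi\in\mathcal A$ with $\widehat\Psi$ smooth and compactly supported in the interior of $Q$. In the variables $r=\xi_1+\xi_2$ and $p=\xi_1-\xi_2$, the equation $(Y-2\tau P)\Phi=\Psi$ reads $2\ii\partial_p\widehat\Phi-2\tau p\widehat\Phi=\widehat\Psi$. It is solved by
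\[
\widehat\Phi(r,p)=\frac{\ee^{-\ii\tau p^2/2}}{2\ii}\int_{-\infty}^p\ee^{\ii\tau q^2/2}\widehat\Psi(r,q)\,\dd q .
\]
The integrand is odd in $q$. So $\widehat\Phi$ is even in $p$, smooth, and compactly supported in $Q$, which gives $\Phi\in\mathcal S$.
\end{proof}

Take $\Psi=f\otimes g-g\otimes f$, and define
\[
\Phi_\tau:=(Y-2\tau P)^{-1}\Psi,\qquad G(\tau):=\langle P\Phi_\tau,\Psi\rangle .
\]
The function $G$ is holomorphic in the upper half-plane. By \eqref{eq:comm} and \eqref{eq:coercive},
\[
\Im G(\tau)=\|\Phi_\tau\|^2+2s\|P\Phi_\tau\|^2\ge0,\qquad|G(\tau)|\le\frac{\|\Psi\|^2}{2s}.
\]
Therefore $G$ is the Cauchy transform of a positive measure of mass at most $\frac12\|\Psi\|^2$. Fatou's lemma gives
\begin{equation}\label{eq:Herglotz}
\int_\R\liminf_{s\downarrow0}\|\Phi_{t+\ii s}\|^2\,\dd t\le\frac\pi2\|\Psi\|^2=\pi\big(\|f\|^2\|g\|^2-|\langle f,g\rangle|^2\big).
\end{equation}

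\subsection{Return to real times}
Fix $t$ for which the integrand in \eqref{eq:Herglotz} is finite. Let $\Phi$ be a weak limit of $\Phi_{t+\ii s}$ along a sequence realizing the lower limit.

For $\Im z>0$, let $k_z\in H^1_+$ be the reproducing kernel, so that $\langle h,k_z\rangle=h(z)$. Put $e_z:=\Omega_t^*k_z$, which lies in $H^1_+$ by \eqref{eq:Lax}. If $\widehat h\in C_c^\infty(0,\infty)$, then \eqref{eq:Omega} gives
\[
\langle(X^*-2tL-z)h,e_z\rangle=\frac{I_+(h)}{2\pi\ii}=0 .
\]
Hence $e_z$ is in the domain of $X^*$, and $(X^*-2tL)e_z=\overline ze_z$. Moreover,
\[
\langle Y\Phi_\tau,e_z\otimes e_w\rangle=\langle\Phi_\tau,X^*e_z\otimes e_w-e_z\otimes X^*e_w\rangle .
\]
To see this, extend $\widehat e_z$ and $\widehat e_w$ from $(0,\infty)$ to functions in $H^1(\R)$ and integrate by parts on $\R^2$. The extensions do not contribute, because $\widehat\Phi_\tau$ and $\widehat{Y\Phi_\tau}$ are supported in $Q$.

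Now pair the equation $(Y-2\tau P)\Phi_\tau=\Psi$ with $e_z\otimes e_w$ and pass to the limit. The result is
\[
(z-w)\langle\Phi,e_z\otimes e_w\rangle=\langle\Psi,e_z\otimes e_w\rangle .
\]
Taking boundary values in $z$ and $w$, we find
\[
(x-y)\,[(\Omega_t\otimes\Omega_t)\Phi](x,y)=\Omega_tf(x)\,\Omega_tg(y)-\Omega_tg(x)\,\Omega_tf(y).
\]
Thus $\int\cB_x(\Omega_tf,\Omega_tg)\,\dd x=\|\Phi\|^2$, and Theorem~\ref{thm:bil} follows from \eqref{eq:Herglotz}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
\subsection{Reduction to a pointwise inequality}
For non-real $\zeta$ we always write $\zeta=\xi\pm\ii\eta$ with $\eta>0$. For $\rho>1$, let
\[
N_\rho(\zeta):=\{\omega\in\C:\ |\omega-\xi|\le\rho\eta,\ |\Im\omega|\ge\eta/\rho\}.
\]
This set meets both half-planes. We fix $\rho:=10^{11}$. No numerical constant below is optimized.

Let $u\in H^2$ be real with finitely many eigenvalues. Put $\cR(\zeta):=(L_u-\zeta)^{-1}$ and $m_\zeta:=\cR(\zeta)\Pi u$. With $\dd A$ denoting area measure, define the \emph{interaction density}
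\begin{equation}\label{eq:D}
\begin{gathered}
\cD[u](x):=\int_\C\int_{N_{2\rho}(\zeta)}\cB_x(m_\zeta,m_\omega)\,\dd A(\omega)\,\dd A(\zeta)+\sum_kd_k,\\
d_k:=\cB_x(\Pi u,\sigma_k)+\sum_j\cB_x(\sigma_j,\sigma_k).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:D}
If $u_0\in H^2$ has finitely many eigenvalues, then $\iint\cD[u(t)](x)\,\dd x\,\dd t\lesssim\|u_0\|^4$.
\end{lemma}
\begin{proof}
By \eqref{eq:Lax}, each function in \eqref{eq:D} evolves by $\Omega_t$, so Theorem~\ref{thm:bil} applies. Since $\sum\|\sigma_j\|^2\le\|\Pi u_0\|^2$, the terms $d_k$ contribute at most $2\pi\|\Pi u_0\|^4$.

Let $\nu$ be the spectral measure of $L_{u_0}$ for the vector $\Pi u_0$. Then
\[
\|m_\zeta\|^2\|m_\omega\|^2-|\langle m_\zeta,m_\omega\rangle|^2=\frac12\iint\frac{|\lambda-\lambda'|^2|\zeta-\omega|^2\,\dd\nu(\lambda)\,\dd\nu(\lambda')}{|\lambda-\zeta|^2|\lambda'-\zeta|^2|\lambda-\omega|^2|\lambda'-\omega|^2}.
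\]
For $\omega\in N_{2\rho}(\zeta)$ and real $\lambda$, we have $|\zeta-\omega|\lesssim\eta$ and $|\lambda-\zeta|\lesssim|\lambda-\omega|$. Also $N_{2\rho}(\zeta)$ has area $O(\eta^2)$. It remains to note that
\[
\int_\C\frac{|\lambda-\lambda'|^2\eta^4}{|\lambda-\zeta|^4|\lambda'-\zeta|^4}\,\dd A(\zeta)
\]
converges. By translation and scaling, its value is the same for all $\lambda\ne\lambda'$.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $u,v\in H^2$ be real and have the same finite set of discrete data. If $\|u\|^2,\|v\|^2\le M$, then for every $x\in\R$,
\[
|\Pi u(x)-\Pi v(x)|^6\lesssim M\big(\cD[u](x)+\cD[v](x)\big).
\]
\end{proposition}

This implies Theorem~\ref{thm:main}. Indeed, suppose first that $u_0$ is a Schwartz function. By (F1)--(F3), Proposition~\ref{prop:compare} applies to $u(t)$ and $u^\sol(t)$ with $M=\|u_0\|^2$. Since $u-u^\sol=2\Re\Pi(u-u^\sol)$, Lemma~\ref{lem:D} gives \eqref{eq:main}. For general $u_0$, choose Schwartz data converging to $u_0$ in $L^2$. By (F2) and well-posedness, the corresponding solutions and their multisoliton parts converge in $L^2$ at every time. Fatou's lemma then gives \eqref{eq:main}.

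The rest of this section proves Proposition~\ref{prop:compare}. We fix $x$ and $M>0$, and assume that $\cD[u](x)+\cD[v](x)$ is finite. We fix any $\delta>0$ with
\[
\delta^6\ge M\big(\cD[u](x)+\cD[v](x)\big).
\]
The goal is to show that $|\Pi u(x)-\Pi v(x)|\lesssim\delta$. Until Section~\ref{sec:matching}, only $u$ is involved.

\subsection{The resolvent at a point}
Define
\[
n(\zeta):=m_\zeta(x),\qquad F(\zeta):=1+n(\zeta),\qquad c:=\Pi u(x),\qquad S:=\sum_j|\sigma_j(x)|^2 .
\]
For any function $G$ of $\zeta$, write $G^\sharp(\zeta):=\overline{G(\overline\zeta)}$. The operator $\eta\cR(\zeta)$ is a contraction for the graph norm of $L_u$, and $\Pi u\in H^1_+$. Hence $\eta|n(\zeta)|$ is bounded on $\C\setminus\R$, and $-\ii\eta\,n(\ii\eta)\to c$ as $\eta\to\infty$.

Let $\theta_\zeta\in L^2_+$ represent the functional $f\mapsto(\cR(\zeta)f)(x)$. Then $\theta_\zeta=(L_u+\ii)\cR(\overline\zeta)\theta_\ii$. Let $\mu$ be $2\pi(1+\lambda^2)$ times the spectral measure of $L_u$ for $\theta_\ii$, so that
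\[
2\pi\langle\theta_\omega,\theta_\zeta\rangle=\int\frac{\dd\mu(\lambda)}{(\lambda-\zeta)(\lambda-\overline\omega)} .
\]
By (F1), $\mu(\{\lambda_j\})=|\sigma_j(x)|^2/|\lambda_j|$. Therefore
\begin{equation}\label{eq:S}
S=\int_{\lambda<0}|\lambda|\,\dd\mu(\lambda).
\end{equation}
Finally, set
\[
H(\zeta):=\int\frac{\eta\,\dd\mu(\lambda)}{|\lambda-\zeta|^2}=2\pi\eta\|\theta_\zeta\|^2,\qquad K(\zeta):=\Big(\frac{H(\zeta)}{M\eta}\Big)^{1/2}+\frac{|F(\zeta)|}{|\zeta|}.
\]
For fixed $\xi$, the function $\eta H(\xi+\ii\eta)$ is nondecreasing in $\eta$. When $u=0$, $\mu$ is Lebesgue measure on $(0,\infty)$ and $H\le\pi$. Since $u$ is bounded, a Neumann series gives $\limsup_{\eta\to\infty}H(\xi+\ii\eta)\le\pi$ in general. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:CS}
|n(\zeta)|^2\le MH(\zeta)/\eta .
\end{equation}

The first identity below is a resolvent counterpart of the Fokas-Ablowitz relation between Jost functions \cite{FA}.

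\begin{lemma}\label{lem:point}
For non-real $\zeta$ and $f,g\in H^1_+$,
\begin{gather}
F(\zeta)F^\sharp(\zeta)=-\zeta\int\frac{\dd\mu(\lambda)}{(\lambda-\zeta)^2},\label{eq:FF}\\
\big|g(x)(\cR(\zeta)f)(x)-f(x)(\cR(\zeta)g)(x)\big|\le\frac{K(\zeta)}{\eta}\big(M\cB_x(f,g)\big)^{1/2}.\label{eq:test}
\end{gather}
In particular,
\begin{equation}\label{eq:FF2}
|F(\zeta)F(\overline\zeta)|\le\frac{|\zeta|H(\zeta)}\eta,\qquad\partial_\eta H(\xi+\ii\eta)=-\Re\frac{F(\zeta)F^\sharp(\zeta)}{\zeta}\Big|_{\zeta=\xi+\ii\eta}.
\end{equation}
\end{lemma}
\begin{proof}
By translation we may take $x=0$. Let $h$ be in the domain of $X^*$, and put $\phi:=\cR(\zeta)h$. By \cite[Section 3.1]{BKV}, $\phi$ is also in the domain of $X^*$, $X^*\phi\in H^1_+$, and
\[
(L_u-\zeta)X^*\phi=X^*h-\ii\phi+\frac{\ii}{2\pi}I_+(\phi)\,\Pi u .
\]
At frequency $0^+$, the equation $(L_u-\zeta)\phi=h$ reads
\[
-\zeta I_+(\phi)=I_+(h)+\langle\phi,\Pi u\rangle=I_+(h)+\langle h,m_{\overline\zeta}\rangle .
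\]
Apply $\cR(\zeta)$ to the first formula and evaluate at $0$, using $(X^*\phi)(0)=I_+(\phi)/(2\pi\ii)$. This gives
\begin{equation}\label{eq:master}
(\cR(\zeta)X^*h)(0)=\ii(\cR(\zeta)^2h)(0)+\frac{\ii F(\zeta)}{2\pi\zeta}\big(I_+(h)+\langle h,m_{\overline\zeta}\rangle\big).
\end{equation}

First take $h=k_{\ii s}$. Then $X^*h=-\ii sh$, $I_+(h)=1$, and $\|h\|=(4\pi s)^{-1/2}$. As $s\downarrow0$, the left-hand side of \eqref{eq:master} tends to $0$. Also $\langle h,m_{\overline\zeta}\rangle\to n^\sharp(\zeta)$, and
\[
(\cR(\zeta)^2h)(0)=\langle h,\cR(\overline\zeta)\theta_\zeta\rangle\to\langle\theta_{\overline\zeta},\theta_\zeta\rangle .
\]
This proves \eqref{eq:FF}, and hence \eqref{eq:FF2}.

Next take $h(y)=(g(0)f(y)-f(0)g(y))/y$. By Hardy's inequality $h\in L^2$, and $\|h\|^2=\cB_0(f,g)$. Since $yh\in L^2_+$, the function $\widehat h$ belongs to $H^1(\R)$ and is constant, hence zero, on $(-\infty,0]$. Thus $I_+(h)=0$ and $X^*h=g(0)f-f(0)g$. Now \eqref{eq:test} follows from \eqref{eq:master} and the bounds $|(\cR(\zeta)^2h)(0)|\le\|\theta_\zeta\|\|h\|/\eta$ and $\|m_{\overline\zeta}\|\le\sqrt M/\eta$.
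\end{proof}

The quantity $\cB_x(m_\zeta,m_\omega)$ is the squared norm of an $L^2$-valued holomorphic function of $(\zeta,\omega)$. The sub-mean value inequality on a polydisc of radius $\eta/(4\rho)$ gives
\[
\cB_x(m_\zeta,m_\omega)\lesssim\eta^{-4}\cD[u](x),\qquad\omega\in N_\rho(\zeta).
\]
Write $n[\omega,\zeta']:=(\cR(\zeta')m_\omega)(x)$, which is the divided difference of $n$. Then \eqref{eq:test} yields
\begin{equation}\label{eq:rank}
\big|n(\zeta)\,n[\omega,\zeta']-n(\omega)\,n[\zeta,\zeta']\big|\lesssim\frac{\delta^3K(\zeta')}{\eta^3},\qquad\omega\in N_\rho(\zeta),\quad\zeta'\in\{\zeta,\overline\zeta\}.
\end{equation}
The left-hand side vanishes if $1/n$ is affine.

\begin{lemma}\label{lem:crude}
For every non-real $\zeta$,
\[
|n(\zeta)|\lesssim1+\frac{\delta H(\zeta)^{1/3}}\eta+\Big(\frac{|\zeta|H(\zeta)}\eta\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume $a:=|n(\zeta)|\ge2$, so that $a\le2|F(\zeta)|$. By the maximum principle, there is $\omega$ with $|\omega-\zeta|=\eta/2$ and $|n(\omega)|\ge a$. For $\zeta'=\overline\zeta$, the expression on the left of \eqref{eq:rank} equals
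\[
n(\zeta)n(\omega)\frac{\zeta-\omega}{(\omega-\overline\zeta)(\zeta-\overline\zeta)}+O\big(|n(\omega)n(\overline\zeta)|/\eta\big).
\]
Dividing by $|n(\omega)|$ and multiplying by $\eta a^2$, we obtain
\[
a^3\lesssim a^2|n(\overline\zeta)|+\delta^3aK(\overline\zeta)/\eta^2 .
\]
By \eqref{eq:CS} and \eqref{eq:FF2}, $a|n(\overline\zeta)|\le a+2|\zeta|H/\eta$ and $aK(\overline\zeta)\le3H/\eta$. Hence $a^3\lesssim a^2+a|\zeta|H/\eta+\delta^3H/\eta^3$, which gives the claim.
\end{proof}

\subsection{A large amplitude requires bound states}
Set $\alpha:=\delta+\sqrt S$. The next proposition is the central step. Its proof follows an approximate pole of $n$ down through the scales, in the spirit of a broad-narrow argument \cite{BG}.

\begin{proposition}\label{prop:amp}
There is an absolute constant $C_0\ge1$ such that
\[
\eta|n(\zeta)|\le C_0\alpha\quad\text{and}\quad H(\zeta)\le14\qquad\text{whenever }\eta|\zeta|\ge C_0^2\alpha^2 .
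\]
In particular, $|c|\le C_0\alpha$.
\end{proposition}
\begin{proof}
Put $T:=10^9$ and $B:=10^{15}T^2$, and note that $\rho=100T$. For $A>0$, let
\[
\gamma(\zeta):=\frac{A^2}{\eta|\zeta|},\qquad W_A:=\{\zeta:\gamma(\zeta)\le B\},\qquad\Sigma(A):=\sup_{W_A}\eta|n| .
\]

\emph{Step 1: control of $H$.} Suppose $\Sigma(A)\le A$, and let $\zeta\in W_A$. For $y\ge\eta$, the points $\xi\pm\ii y$ belong to $W_A$. So $|FF^\sharp-1|\le2A/y+A^2/y^2$ there, and $|\xi+\ii y|\ge\max(|\zeta|,y)$. Integrating \eqref{eq:FF2} down from $y=\infty$ gives
\begin{equation}\label{eq:Hbound}
H(\zeta)\le\tfrac32\pi+4\gamma(\zeta)^{1/2}+\gamma(\zeta)\le7(1+\gamma(\zeta)).
\end{equation}
It therefore suffices to show that $\Sigma(C_0\alpha)\le C_0\alpha$ for some absolute $C_0$.

The function $\Sigma$ is bounded and nonincreasing. It is also continuous. Indeed, for $A'<A$, multiplying imaginary parts by $(A/A')^2$ maps $W_{A'}$ into $W_A$, and $\eta|\partial_\eta(\eta n)|$ is bounded by Cauchy's estimate. Hence, if $\Sigma(C_0\alpha)>C_0\alpha$, there is $A>C_0\alpha$ with $\Sigma(A)=A$. We fix this $A$ and derive a contradiction for large $C_0$.

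\emph{Step 2: an approximate pole.} Call $\zeta$ \emph{heavy} if $\zeta\in W_A$ and $\eta|n(\zeta)|\ge A/4$. Put
\[
w(\zeta):=\gamma(\zeta)+\frac{A^2}{M\eta}.
\]
At a heavy point, \eqref{eq:Hbound} and \eqref{eq:CS} give $H\lesssim1$ and $w\lesssim1$. Since $|F|\le1+A/\eta$ and $A/|\zeta|\le\gamma^{1/2}$, we also have $AK\lesssim w^{1/2}$.

Let $\zeta$ be heavy, and let $\Lambda$ be the first-order Taylor polynomial of $1/n$ at $\zeta$. Then
\[
n(\zeta)\,n[\omega,\zeta]-n(\omega)\,n'(\zeta)=\frac{n(\zeta)^2}{\omega-\zeta}\big(n(\omega)\Lambda(\omega)-1\big).
\]
So \eqref{eq:rank} with $\zeta'=\zeta$ gives, for an absolute constant $C_1$,
\begin{equation}\label{eq:pole}
|n(\omega)\Lambda(\omega)-1|\le\epsilon(\zeta):=C_1(\delta/A)^3w(\zeta)^{1/2},\qquad\omega\in N_\rho(\zeta).
\end{equation}
Since $\delta/A<1/C_0$, we can choose $C_0\ge20$ so that $\epsilon\le10^{-3}$ at every heavy point.

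Take $\omega=\xi\pm8\ii\eta$ in the same half-plane as $\zeta$. Then $\omega\in W_A$, so $|n(\omega)|\le A/(8\eta)\le\frac12|n(\zeta)|$. By \eqref{eq:pole}, $|\Lambda(\omega)|\ge2(1-\epsilon)|\Lambda(\zeta)|$. Thus $\Lambda$ is not constant. Write $\Lambda(\cdot)=(z-\cdot)/c_0$. Then $|z-\zeta|+7\eta\ge2(1-\epsilon)|z-\zeta|$. Also, \eqref{eq:pole} shows that $z\notin N_\rho(\zeta)$. Since $|c_0|=|z-\zeta||n(\zeta)|$, we conclude that
\begin{equation}\label{eq:z}
|z-\zeta|\le8\eta,\qquad|\Im z|<\eta/\rho,\qquad|c_0|\ge A/8 .
\end{equation}

\emph{Step 3: descent.} Let $\eta^+:=\eta/100$ and $\zeta^+:=\Re z\pm\ii\eta^+$, with the sign of $\Im z$ (either sign if $\Im z=0$). Then $\zeta^+\in N_\rho(\zeta)$, and
\[
\eta^+|n(\zeta^+)|\ge\frac{(1-\epsilon)|c_0|\,\eta^+}{\eta^+-|\Im z|}\ge\frac{(1-\epsilon)|c_0|\,\eta}{\eta-|\Im z|}\ge(1-\epsilon)\,\eta|n(\zeta)| .
\]
Moreover, $|\zeta|/1001\le|\zeta^+|\le10|\zeta|$. Hence
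\[
10\gamma(\zeta)\le\gamma(\zeta^+)\le10^6\gamma(\zeta),\qquad w(\zeta^+)\ge10w(\zeta).
\]
Start from a point $\zeta_0\in W_A$ at which $\eta|n|\ge A/2$, and iterate $\zeta_{l+1}:=\zeta_l^+$. If $\zeta_0,\dots,\zeta_l$ are heavy, the geometric growth of $w$ gives
\[
\sum_{i\le l}\epsilon(\zeta_i)\le2\epsilon(\zeta_l)\le2\cdot10^{-3}.
\]
So $\eta|n|\ge A/4$ at $\zeta_{l+1}$. The points therefore remain heavy until they leave $W_A$, which must happen because $\gamma$ grows. The last heavy point, which we now call $\zeta$, satisfies $\gamma(\zeta)\ge10^{-6}B$.

\emph{Step 4: the pole is negative.} Let $z$ and $c_0$ belong to this point $\zeta$. Put
\[
\xi_0:=\Re z,\qquad y_0:=10\eta,\qquad\omega_y:=\xi_0+\ii y\quad(y_0\le y\le Ty_0).
\]
The points $\omega_y$ and $\overline{\omega_y}$ belong to $N_\rho(\zeta)$, and $\eta|\zeta|\le y|\omega_y|\le200T^2\eta|\zeta|$. Hence $\omega_y\in W_A$ and $(A/y)^2\ge\gamma(\omega_y)\ge10^6$. By \eqref{eq:pole} and \eqref{eq:z},
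\begin{equation}\label{eq:FFpole}
F(\omega_y)F^\sharp(\omega_y)=-\frac{|c_0|^2}{y^2}(1+\vartheta_y),\qquad|\vartheta_y|\le\frac1{10}.
\end{equation}
Together with \eqref{eq:FF2} and \eqref{eq:Hbound}, this gives
\begin{equation}\label{eq:two}
\frac{A^2}{100|\omega_y|}\le yH(\omega_y)\le\frac{14A^2}{|\omega_y|}.
\end{equation}
The middle term is nondecreasing in $y$. Comparing $y=y_0$ with $y=Ty_0$, we get $Ty_0\le1400(|\xi_0|+y_0)$. In particular, $|\xi_0|\ge10y_1$, where $y_1:=10^4y_0$.

Suppose that $\xi_0>0$. Then \eqref{eq:FF2} and \eqref{eq:FFpole} show that $H(\omega_y)$ increases on $[y_0,y_1]$. But \eqref{eq:two} gives $H(\omega_{y_1})<H(\omega_{y_0})$. So $\xi_0<0$.

For $|\lambda-\xi_0|\ge y_1$ we have $|\lambda-\omega_{y_0}|^{-2}\le2|\lambda-\omega_{y_1}|^{-2}$. Hence
\[
y_0H(\omega_{y_0})\le\mu([\xi_0-y_1,\xi_0+y_1])+2\cdot10^{-8}\,y_1H(\omega_{y_1}).
\]
By \eqref{eq:two}, this interval has $\mu$-measure at least $A^2/(200|\xi_0|)$. It is contained in $(-\infty,-0.9|\xi_0|]$, so \eqref{eq:S} gives $S\ge A^2/300$. This contradicts $A>C_0\alpha\ge20\sqrt S$.
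\end{proof}

We will also need bounds that remain valid all the way down to the real axis. Put $C_2:=224C_0$ and
\[
\mathcal U_\kappa:=\{\zeta\notin\R:\ \kappa/50\le|\zeta|\le5\kappa\}.
\]

\begin{lemma}\label{lem:annulus}
If $\alpha/C_2\le\kappa\le M$, then on $\mathcal U_\kappa$,
\[
|n(\zeta)|\lesssim\frac\alpha\kappa\Big(\frac\kappa\eta\Big)^2,\qquad|F(\zeta)|+\kappa K(\zeta)\lesssim\Big(\frac\kappa\eta\Big)^2 .
\]
\end{lemma}
\begin{proof}
If $\eta|\zeta|\ge C_0^2\alpha^2$, use Proposition~\ref{prop:amp}. Otherwise, put $y:=C_0^2\alpha^2/|\zeta|>\eta$. By monotonicity and Proposition~\ref{prop:amp},
\[
\eta H(\zeta)\le yH(\xi+\ii y)\le14y .
\]
Hence $H\lesssim\alpha^2/(\eta\kappa)\lesssim\kappa/\eta$. Since $\eta<y\lesssim\alpha$, Lemma~\ref{lem:crude} gives $|n|\lesssim(\alpha/\eta)(\kappa/\eta)^{1/3}$. The bounds on $F$ and $K$ follow, using $\kappa\le M$.
\end{proof}

\subsection{Points occupied by a soliton}
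\begin{lemma}\label{lem:soliton}
Suppose that $S\ge\delta^2$, and put $E:=\delta^3/\sqrt S\le\delta^2$. There is an eigenvalue $-\kappa$ of $L_u$ with $2\sqrt S/C_2\le\kappa\le M$ and the following properties.

First, if $F_0(\zeta):=1-c/(\zeta+\kappa)$, then for every $\kappa'\in[\kappa,M]$,
\begin{equation}\label{eq:F0}
|F(\zeta)-F_0(\zeta)|\lesssim\frac E{\kappa'^2}\Big(\frac{\kappa'}\eta\Big)^3,\qquad\zeta\in\mathcal U_{\kappa'}.
\end{equation}
Second, if $\ell_j:=\min(1,|\lambda_j+\kappa|/\kappa)$, then
\begin{equation}\label{eq:var}
\sum_j\ell_j^2|\sigma_j(x)|^2\lesssim E^2/\kappa^2 .
\end{equation}
\end{lemma}
\begin{proof}
Here $\alpha\le2\sqrt S$. With $y:=C_0\alpha$, Proposition~\ref{prop:amp} gives
\[
\mu([-y,y])\le2yH(\ii y)\le56C_0\sqrt S .
\]
By \eqref{eq:S}, the eigenvalues with $|\lambda_j|\le2\sqrt S/C_2$ contribute at most $S/2$ to $S$. Since $M\sum_kd_k\le\delta^6$, one of the remaining indices $k$ satisfies
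\[
\sigma_k(x)\ne0,\qquad Md_k\le2E^2|\sigma_k(x)|^2 .
\]
Put $\kappa:=-\lambda_k$. By (F2), $\kappa\le M$.

Apply \eqref{eq:test} with $f=\Pi u$ and $g=\sigma_k$, and divide by $|\sigma_k(x)|$. This gives $|F-F_0|\le2EK/\eta$, so \eqref{eq:F0} follows from Lemma~\ref{lem:annulus}. Next apply \eqref{eq:test} with $f=\sigma_j$, $g=\sigma_k$, and $\zeta=\ii\kappa$. Squaring and summing over $j$, we obtain
\[
\sum_j|\sigma_j(x)|^2\Big|\frac1{\lambda_j-\ii\kappa}-\frac1{\lambda_k-\ii\kappa}\Big|^2\le\frac{2E^2K(\ii\kappa)^2}{\kappa^2}\lesssim\frac{E^2}{\kappa^4}.
\]
This implies \eqref{eq:var}.
\end{proof}

\subsection{Matching two potentials}\label{sec:matching}
From now on, a tilde marks the quantities belonging to $v$. The hypothesis that $u$ and $v$ have the same discrete data is used only through the following computation. By \eqref{eq:Laurent} and $\ii(\overline{p_j}-p_j)=-1/\lambda_j$,
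\begin{equation}\label{eq:nores}
\frac{F(\zeta)\widetilde F^\sharp(\zeta)}{\zeta}=\frac{\sigma_j(x)\overline{\widetilde\sigma_j(x)}}{\lambda_j(\zeta-\lambda_j)^2}+O(1),\qquad\zeta\to\lambda_j,
\end{equation}
where the $O(1)$ term depends on $u$ and $v$. Thus this function has no residues in the left half-plane.

We exploit this with the Helffer-Sj\"ostrand device \cite{HS}. Fix four smooth real functions $\chi_0,\chi_1,\chi_2,\chi_*$ such that:
\begin{itemize}
\item for $l=0,1,2$, $\chi_l$ is supported in $[-4,-1/50]$ and equals $(1+\lambda)^l$ on $[-2,-1/25]$;
\item $\chi_*$ is supported in $[-4,-1/4]$ and equals $1$ near $-1$.
\end{itemize}
Extend each such $\chi$ to $\C$ by
\[
\chi(a+\ii b):=\psi(b)\sum_{m=0}^6\chi^{(m)}(a)\frac{(\ii b)^m}{m!},
\]
where $\psi\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then $|\overline\partial\chi|\lesssim|b|^6$. For $\kappa>0$, let
\[
\cI_\chi(G):=-\frac1\pi\int_\C\overline\partial_\zeta\big[\chi(\zeta/\kappa)\big]\,\frac{G(\zeta)}\zeta\,\dd A(\zeta).
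\]
If $|G|\le(\kappa/\eta)^6$ on $\mathcal U_\kappa$, then $|\cI_\chi(G)|\lesssim1$. Suppose instead that $G/\zeta$ is meromorphic in the left half-plane, with real poles $\lambda$ and principal parts $a_1(\zeta-\lambda)^{-1}+a_2(\zeta-\lambda)^{-2}$. Then the Cauchy-Pompeiu formula shows that $\cI_\chi(G)$ is the sum over the poles of
\[
a_1\chi(\lambda/\kappa)+a_2\kappa^{-1}\chi'(\lambda/\kappa).
\]

\begin{lemma}\label{lem:match}
Suppose that $S\ge\delta^2$, and let $\kappa$, $E$, $F_0$ be as in Lemma~\ref{lem:soliton}. Suppose also that $\widetilde\alpha\le C_2\kappa$, and that $\widetilde F_0$ is a rational function with
\[
|\widetilde F-\widetilde F_0|\lesssim\widetilde E\kappa^{-2}(\kappa/\eta)^3\quad\text{on }\mathcal U_\kappa
\]
for some $\widetilde E\ge0$. Then
\begin{equation}\label{eq:match}
|\cI_\chi(F_0\widetilde F_0^\sharp)|\lesssim(E+\widetilde E)/\kappa^2\qquad\text{for }\chi=\chi_0,\chi_2,\chi_* .
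\end{equation}
Moreover,
\begin{equation}\label{eq:self}
|1-c/\kappa|^2=1+O(E/\kappa^2),\qquad|c|^2=S+O(E).
\end{equation}
\end{lemma}
\begin{proof}
On $\mathcal U_\kappa$ we have $|\widetilde F|\lesssim(\kappa/\eta)^2$ by Lemma~\ref{lem:annulus}. We also have $|F_0|\lesssim\kappa/\eta$, because $|c|\le C_0\alpha\lesssim\kappa$. Write
\[
F\widetilde F^\sharp-F_0\widetilde F_0^\sharp=(F-F_0)\widetilde F^\sharp+F_0(\widetilde F-\widetilde F_0)^\sharp .
\]
By \eqref{eq:F0} and \eqref{eq:nores}, for each of the four cutoffs,
\begin{equation}\label{eq:I}
\cI_\chi(F_0\widetilde F_0^\sharp)=\sum_j\frac{\chi'(\lambda_j/\kappa)}{\kappa\lambda_j}\sigma_j(x)\overline{\widetilde\sigma_j(x)}+O\Big(\frac{E+\widetilde E}{\kappa^2}\Big).
\end{equation}
If $\chi\ne\chi_1$, then $\chi'(-1)=0$, so the $j$th coefficient in the sum is $O(\ell_j/\kappa^2)$. By \eqref{eq:var} and the Cauchy-Schwarz inequality, the sum is $O(E\widetilde S^{1/2}/\kappa^3)=O(E/\kappa^2)$. This proves \eqref{eq:match}.

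Now take $v=u$, $\widetilde F_0=F_0$, and $\widetilde E=E$. The only pole of $F_0F_0^\sharp$ is $-\kappa$, and
\[
\cI_{\chi_0}(F_0F_0^\sharp)=1-|1-c/\kappa|^2,\qquad\cI_{\chi_1}(F_0F_0^\sharp)=-|c|^2/\kappa^2 .
\]
For $\chi=\chi_1$, the $j$th coefficient in \eqref{eq:I} is $-\kappa^{-2}+O(\ell_j/\kappa^2)$. So the sum equals $-S/\kappa^2+O(E/\kappa^2)$. Both parts of \eqref{eq:self} follow.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:compare}}
Let $\Gamma\ge1$ be a large absolute constant. None of the implicit constants so far depends on it. Call $u$ \emph{occupied} if $\sqrt S\ge\Gamma\delta$, and likewise for $v$. If $u$ is occupied, then $E\le S/\Gamma^3\lesssim\kappa^2/\Gamma^3$. So for large $\Gamma$, \eqref{eq:self} gives
\begin{equation}\label{eq:occ}
|c|^2\ge S/2,\qquad|c|\le3\kappa,\qquad|1-c/\kappa|\ge1/2 .
\end{equation}
We must show that $|c-\widetilde c|\lesssim\delta$. By symmetry there are three cases.

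\emph{Case 1: neither potential is occupied.} Proposition~\ref{prop:amp} gives $|c|+|\widetilde c|\lesssim\Gamma\delta$.

\emph{Case 2: $u$ is occupied and $v$ is not.} Here $|\widetilde c|\lesssim\Gamma\delta$ and
\[
\widetilde\alpha\le2\Gamma\delta\le2\sqrt S\le C_2\kappa .
\]
By Lemma~\ref{lem:annulus}, we may use \eqref{eq:match} with $\widetilde F_0=1$ and $\widetilde E=\kappa\widetilde\alpha$. Since $\cI_{\chi_0}(F_0)=c/\kappa$, we get $|c|\lesssim E/\kappa+\widetilde\alpha\lesssim\Gamma\delta$.

\emph{Case 3: both potentials are occupied, and $\widetilde\kappa\le\kappa$.} We have $\widetilde\alpha\le C_2\widetilde\kappa\le C_2\kappa$. Apply \eqref{eq:F0} to $v$ with $\kappa'=\kappa$. It shows that \eqref{eq:match} holds with
\[
\widetilde F_0=1-\frac{\widetilde c}{\zeta+\widetilde\kappa},\qquad\widetilde E=\frac{\delta^3}{\widetilde S^{1/2}}\le\delta^2 .
\]
The right-hand side of \eqref{eq:match} is then $O(\delta^2/\kappa^2)$.

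We first rule out $\widetilde\kappa<\kappa/20$. In that situation,
\[
\cI_{\chi_*}(F_0\widetilde F_0^\sharp)=\frac c\kappa\,\widetilde F_0^\sharp(-\kappa),
\]
and $|\widetilde F_0(-\kappa)|\ge1-3/19$ by \eqref{eq:occ} for $v$. Hence $\sqrt S\lesssim|c|\lesssim\delta^2/\kappa\lesssim\delta^2/\sqrt S$. This is impossible when $\Gamma$ is large. So $\kappa/20\le\widetilde\kappa\le\kappa$.

Put $a:=1-c/\kappa$ and $\widetilde a:=1-\widetilde c/\widetilde\kappa$. The residues of $F_0\widetilde F_0^\sharp/\zeta$ add up to $1$, and the residue at $0$ is $a\overline{\widetilde a}$. Therefore
\[
1-a\overline{\widetilde a}=\cI_{\chi_0}(F_0\widetilde F_0^\sharp)=O(\delta^2/\kappa^2).
\]
By \eqref{eq:self} for $v$, also $1-|\widetilde a|^2=O(\delta^2/\kappa^2)$. Since $|\widetilde a|\ge1/2$, subtracting gives
\begin{equation}\label{eq:a}
\kappa|a-\widetilde a|\lesssim\delta^2/\kappa\lesssim\delta .
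\end{equation}

Next put $\Delta:=\kappa-\widetilde\kappa$. Computing the residue at $-\widetilde\kappa$, we find
\[
\cI_{\chi_2}(F_0\widetilde F_0^\sharp)=\frac{\overline{\widetilde c}\,\Delta(\Delta-c)}{\widetilde\kappa\kappa^2}.
\]
Hence $|\widetilde c|\,\Delta\,|\Delta-c|\lesssim\kappa\delta^2$. By \eqref{eq:self}, $2\kappa\Re c=|c|^2+O(E)$. For large $\Gamma$, it follows that
\[
|\Delta-c|^2=\Delta^2+|c|^2\frac{\widetilde\kappa}\kappa+O(E)\ge\frac S{50}.
\]
Consequently,
\begin{equation}\label{eq:Delta}
|\widetilde c|\,\Delta/\widetilde\kappa\lesssim\delta^2/\sqrt S\le\delta .
\end{equation}
Finally, $c-\widetilde c=\kappa(\widetilde a-a)+\widetilde c\,\Delta/\widetilde\kappa$. So \eqref{eq:a} and \eqref{eq:Delta} give $|c-\widetilde c|\lesssim\delta$.

This proves Proposition~\ref{prop:compare}, and with it Theorem~\ref{thm:main}. \qed

\appendix
\section{Proof of Corollary~\ref{cor:main}}
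Part (i) follows by H\"older's inequality from \eqref{eq:main} and the bound $\|u(t)-u^\sol(t)\|\le2\|u_0\|$. Part (ii) holds because $u^\sol\ge0$ implies $|\min(u,0)|\le|u-u^\sol|$.

For (iii), if $L_{u_0}\ge0$, then $u^\sol=0$ and Theorem~\ref{thm:main} applies. This is the case when $u_0\le0$. Conversely, let $-\kappa<0$ be an eigenvalue, and let $\varphi$ be a corresponding normalized eigenfunction of $L_{u(t)}$. Put $e:=\langle D\varphi,\varphi\rangle$. By the H\"older and Gagliardo-Nirenberg inequalities,
\[
\kappa+e=\int u(t)|\varphi|^2\,\dd x\le\|u(t)\|_{L^6}\|\varphi\|_{L^{12/5}}^2\lesssim\|u(t)\|_{L^6}\,e^{1/6}.
\]
Thus $\|u(t)\|_{L^6}\gtrsim\kappa^{5/6}$ for every $t$, and $u\notin L^6(\R^2)$.

For (iv), constants may depend on $u_0$. Let $\sigma_j$ now refer to $u^\sol(t)$, and put $p_j(t):=p_j+2t\lambda_j$. By (F3) and \eqref{eq:Laurent},
\[
\sigma_j(x)=\frac{\ii}{x+p_j(t)}\Big(1+\sum_{k\ne j}\frac{\sigma_k(x)}{\lambda_k-\lambda_j}\Big).
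\]
The eigenvalue equation and the conservation of $\|u^\sol(t)\|$ bound each $\sigma_k$ in $H^1$, uniformly in $t$. The formula therefore gives $|\sigma_j(x)|\lesssim|x+p_j(t)|^{-1}$. Inserting this bound into the same formula and using $u^\sol=2\Re\sum_j\sigma_j$, we obtain
\[
\Big|u^\sol(t,x)-\sum_{j=1}^NR_{p_j}(x+2\lambda_jt)\Big|\lesssim\sum_{j\ne k}\frac1{|x+p_j(t)|\,|x+p_k(t)|}.
\]
Each term on the right belongs to $L^6(\R^2)$, as the change of variables $(t,x)\mapsto(x+2\lambda_jt,\,x+2\lambda_kt)$ shows. Together with Theorem~\ref{thm:main}, this proves (iv). \qed

\end{document}
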